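\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{H}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kb}{\overline{K}}

\begin{document}
\title{Hilbert's irreducibility theorem along isogeny classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

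\begin{abstract}
Given a principally polarized abelian variety $A$ of dimension $g$ over a number field $K$, and a finite cover of the moduli space $\Ag$, we ask whether the isogeny class of $A$ contains points with irreducible fibre. We prove that almost all of its points have this property, even over the field $K^{\mathrm{ab}}(A_{\mathrm{tors}})$, provided that the cover has no nontrivial modular subcover. Nothing is assumed about $A$, and for $g\ge 2$ the condition on the cover cannot be weakened. As an application, Serre's obstruction to being a Jacobian survives over $K^{\mathrm{ab}}(A_{\mathrm{tors}})$ for almost all members of the isogeny class of any abelian threefold.
\end{abstract}
\maketitle

\section{Introduction and main results}

Given a number field $K\subset\Kb\subset\cc$, a principally polarized abelian variety $A/K$ of dimension $g\ge1$ and an integer $N\ge 1$, let $\LL_N(A)$ be the set of \emph{Lagrangians} of $A[N]$, that is, of isotropic subgroups isomorphic to $(\zz/N)^g$. For $L\in\LL_N(A)$, the quotient $A/L$ is again principally polarized. It defines a point $y_L$ of the coarse moduli space $\Ag$, which is rational over
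$$\Omega:=K^{\mathrm{ab}}(A_{\mathrm{tors}}).$$
We refer to the $y_L$ as the members of the \emph{isogeny class} of $A$. A property is said to hold for \emph{almost all} members if the proportion $\delta(N)$ of those $L\in\LL_N(A)$ for which it fails satisfies $\sum_{N\le X}\delta(N)=o(X)$. A \emph{cover} is a finite surjective $K$-morphism $\pi:Z\to\Ag$, with $Z$ normal and geometrically irreducible.

Hilbert's irreducibility theorem has been extended to several distinguished sets of points on algebraic groups. Dvornicich and Zannier \cite{DZ} treated torsion points of tori, with irreducibility over the cyclotomic closure of $K$. Zannier \cite{Za} treated Zariski-dense cyclic subgroups of tori and of powers of a non-CM elliptic curve. Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ} treated Zariski-dense groups of rational points on arbitrary abelian varieties. In each case the only obstruction comes from unramified subcovers. Isogeny classes are the counterparts on $\Ag$ of groups of finite rank, cf.\ \cite{Pi}, and one is led to the following:

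\begin{question}\label{q}
Which covers of $\Ag$ have irreducible fibres above members of a given isogeny class?
\end{question}

The field $K(A_{\mathrm{tors}})$ is Hilbertian \cite{BFW}, but this does not place a good specialization in any prescribed set. Results on rational points do not apply either, since an isogeny class has only finitely many points over each number field \cite{Fa}. To our knowledge, Question \ref{q} has not been answered even for $g=1$. For other recent work on fibres above algebraic points, see \cite{KN}.

Write $\Ag(\cc)=\Gamma\backslash\hh$, where $\Gamma=\Sp_{2g}(\zz)$ and $\hh$ is the Siegel upper half space. We call a cover \emph{modular} if over $\cc$ it is isomorphic to $\Gamma'\backslash\hh\to\Gamma\backslash\hh$ for a subgroup $\Gamma'$ of finite index. Our main result is:

\begin{theorem}\label{thm:main}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$. Let $\pi:Z\to\Ag$ be a cover which, over $\Kb$, does not factor through a modular cover of degree $>1$. Then the fibre $\pi^{-1}(y_L)$ is irreducible over $\Omega$ for almost all members $y_L$ of the isogeny class of $A$.
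\end{theorem}

It is deduced from the following statement on points in the fibres.

\begin{theorem}\label{thm:points}
Let $A/K$ be as above, and let $\pi:Z\to\Ag$ be a cover which is not modular. Then $y_L\notin\pi(Z(\Omega))$ for almost all members $y_L$ of the isogeny class of $A$.
\end{theorem}

\begin{remark}
For $g\ge2$, the hypotheses on $\pi$ cannot be weakened. By the congruence subgroup property \cite{BMS}, after enlarging $K$, a modular cover is dominated by a moduli space with full level structure. All torsion of $A/L$ is rational over $\Omega$, so every point of such a cover above $y_L$ is rational over $\Omega$.
\end{remark}

When the Galois action is large, there are no exceptions at all in most degrees:

\begin{kor}\label{kor:open}
Suppose that the Galois image of $A$ is open in $\GSp_{2g}(\widehat\zz)$. Then, for a set of integers $N$ of density $1$, the conclusions of Theorems \ref{thm:main} and \ref{thm:points} hold for every $L\in\LL_N(A)$.
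\end{kor}

By \cite{Se}, this applies to every elliptic curve $E/K$ without complex multiplication. For example, let $a\in K\setminus\{1728\}$. Then for a set of $N$ of density $1$, none of the numbers $j(E/L)-a$, with $L$ cyclic of order $N$, is a square in $K^{\mathrm{ab}}(E_{\mathrm{tors}})$.

\begin{remark}
We do not prove that the exceptional members lie in a proper closed subset of $\Ag$; in particular, our argument gives nothing for prime $N$. For $g=1$, it also gives nothing for the modular covers attached to noncongruence subgroups.
\end{remark}

The usual way to control a specialization is to find a prime at which it meets the branch locus, and to read off the inertia group there \cite{Be}. For $g=1$ such primes are supplied by Charles \cite{Ch}, but inertia groups obtained in this way are known only up to conjugacy, and need not generate a transitive group. We use instead a prime $p\mid N$ at which the specialization \emph{avoids} the branch locus. An inertia element $\tau$ at $p$ moves $y_L$ inside its residue disc. If $z\in Z(\Omega)$ lies above $y_L$, then $z,\tau z,\dots,\tau^{V-1}z$ all lie on the same sheet over this disc. The corresponding $V$ Hecke translates of the cover are nevertheless independent. The discrepancy produces an auxiliary polynomial which is extremely small at these points, so that it vanishes by the product formula. This confines the exceptional members to a hypersurface of controlled degree.

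Playing a Galois congruence against the product formula is an idea from the theory of lower bounds for heights, see Dobrowolski \cite{Do} and Amoroso--Dvornicich \cite{AD}. The use of the centralizer of an inertia element in a torsion field follows Habegger \cite{Ha}. To bound the number of Hecke points on a hypersurface we use the estimate of Clozel--Oh--Ullmo \cite{COU}.

Section \ref{sec:est} contains three estimates, which are combined in Section \ref{sec:proof}. The appendix gives an application to Jacobians of curves of genus $3$.

\section{Preliminaries}

\subsection{Modular forms and volumes}
Put $d=g(g+1)/2=\dim\Ag$. Modular forms are on $\Gamma$ unless another group is named, and are holomorphic at the cusps if $g=1$. For their algebraic theory and for the Satake compactification, see \cite[Chapter V]{FC}. We identify subsets of $\Ag(\cc)$ with $\Gamma$-invariant subsets of $\hh$, and likewise for functions.

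Give $\hh$ its invariant metric. Let $\nu_j$ be the $2j$-dimensional Hausdorff measure on the manifold $\Gamma(3)\backslash\hh$, and let $\mu$ be the probability measure proportional to $\nu_d$. The volume of an irreducible $j$-dimensional closed subvariety of $\Gamma(3)\backslash\hh$ is a constant multiple of its degree with respect to the Hodge bundle, which is ample on the Satake compactification; see \cite{Mu} and \cite[\S5.3]{KY}. This gives:

\begin{prop}\label{prop:vol}
There are $c,C>0$, depending only on $g$, such that:
\begin{itemize}
\item[i)] $c\le\nu_j(W)<\infty$ for every Zariski-closed $W\subset\Ag(\cc)$ of dimension $j\ge0$.
\item[ii)] $\nu_{d-1}(\{\Psi=0\})\le C\varkappa$ for every nonzero modular form $\Psi$ of weight $\varkappa$.
\end{itemize}
\end{prop}

For a form $\Psi$ of weight $\varkappa$ on $\Gamma(p)$, its \emph{norm} $\prod_{\gamma\in\Gamma(p)\backslash\Gamma}\Psi|\gamma$ is a form on $\Gamma$ of weight at most $\varkappa p^{4g^2}$.

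\begin{lemma}\label{lem:dim}
The space of modular forms of weight $\varkappa\ge1$ on $\Gamma(p)$ has dimension at most $(C\varkappa p^{4g^2})^d$, with $C$ depending only on $g$.
\end{lemma}
\begin{proof}
Fix $s_0\in\hh$ at which $\hh\to\Ag(\cc)$ is a local isomorphism. By B\'ezout's theorem on the Satake compactification, a nonzero form on $\Gamma$ vanishes at $s_0$ to order at most a constant times its weight. Taking norms, a nonzero form of weight $\varkappa$ on $\Gamma(p)$ vanishes there to order $O(\varkappa p^{4g^2})$. Such forms are therefore determined by their Taylor polynomials of that order.
\end{proof}

\subsection{Hecke operators}\label{sec:hecke}
Let $a\in\GSp_{2g}(\qq)$ have positive multiplier. For a $\Gamma$-invariant function $\varphi$ on $\hh$, let $T_a\varphi(s)$ be the average of $\varphi(a\gamma s)$ over $\gamma\in\Gamma$. Averages over $\Gamma$ are always taken in a sufficiently large finite quotient. Since $a$ acts by an isometry, unfolding to $(\Gamma(3)\cap a^{-1}\Gamma(3)a)\backslash\hh$ gives
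\begin{equation}\label{eq:adj}
\int (T_a\varphi)\,\psi\,d\nu_j=\int\varphi\,(T_{a^{-1}}\psi)\,d\nu_j
\end{equation}
for all nonnegative $\Gamma$-invariant Borel functions $\varphi,\psi$. Let $\|T_a\|_0\le1$ be the norm of $T_a$ on the $\Gamma$-invariant functions of mean zero in $L^2(\mu)$.

Write $T_N$ for $T_a$ with $a=\mathrm{diag}(1_g,N1_g)$. In this case $T_a=T_{a^{-1}}$. If $B_s$ is the abelian variety with period matrix $s$, then the Lagrangians $L$ of $B_s[N]=(\zz/N)^{2g}$ correspond bijectively, and independently of $s$, to the cosets $\Gamma\gamma\subset\Gamma a\Gamma$, in such a way that $B_s/L\cong B_{\gamma s}$. Thus $T_N\varphi(B)$ is the average of $\varphi(B/L)$ over $L\in\LL_N(B)$, and $T_{MN}=T_MT_N$ for coprime $M,N$.

\begin{prop}\label{prop:cou}
There are $C,\theta>0$, depending only on $g$, such that for every prime $\ell$ and every $a\in\Sp_{2g}(\zz[1/\ell])\setminus\Gamma$, one has
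$$\|T_a\|_0\le C\ell^{-\theta}\qquad\text{and}\qquad\|T_\ell\|_0\le C\ell^{-\theta}.$$
\end{prop}
\begin{proof}
The first bound is a special case of \cite[Theorem 1.1]{COU}. For the second, $T_\ell$ is self-adjoint, and $T_\ell^2$ is the average over $\gamma\in\Gamma$ of the operators $T_{b^{-1}\gamma b}$, where $b=\mathrm{diag}(1_g,\ell1_g)$. The proportion of $\gamma$ with $b^{-1}\gamma b\in\Gamma$ is $1/|\LL_\ell|<1/\ell$. Now apply the first bound and decrease $\theta$.
\end{proof}

\subsection{Heights and inertia}
Let $h$ be the absolute logarithmic Weil height. For a place $w$ of $\Kb$ above $p$, normalize $|p|_w=1/p$. For $\alpha\in\Kb^\times$, the equality $h(\alpha)=h(1/\alpha)$ gives
\begin{equation}\label{eq:liou}
h(\alpha)\ \ge\ \int_{\Gal(\Kb/\qq)}\log^+\frac1{|\sigma\alpha|_w}\,d\sigma ,
\end{equation}
where $d\sigma$ is the Haar probability measure.

The stable Faltings height satisfies $h_F(A/L)\le h_F(A)+\frac12\log|L|$. Moreover, a Weil height on the Satake compactification is $O(\max(1,h_F))$ on $\Ag(\Kb)$; see \cite{Fa} and \cite{Pa}. Hence:

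\begin{prop}\label{prop:height}
For $N\ge2$ and $L\in\LL_N(A)$, the Weil height of $y_L$ is $O(\log N)$, with a constant independent of $N$ and $L$.
\end{prop}

Next, we show that inertia at $p$ moves most Lagrangians of $A[p]$.

\begin{lemma}\label{lem:inertia}
Let $p>2$ be unramified in $K$, and let $w\mid p$ be a place of $\Kb$ at which $A$ has good reduction. Then the inertia group of $w$ in $\Gal(\Kb/K)$ contains an element $\tau$ such that, for each $0<i<p-1$, the proportion of $\LL_p(A)$ fixed by $\tau^i$ is $O(1/p)$. The constant depends only on $g$.
\end{lemma}
\begin{proof}
Let $\tau$ map to a topological generator of tame inertia, and let $\lambda\in\overline{\ff}_p$ be an eigenvalue of $\tau$ on $A[p]$. By Raynaud's theorem \cite[Corollaire 3.4.4]{Ra}, one has $\lambda=\psi(\tau)^{\sum_{j<b}e_jp^j}$, where $\psi$ is a fundamental character of some level $b$, and $e_j\in\{0,1\}$. The multiplier of $\tau$ is the value $\psi(\tau)^{\sum_{j<b}p^j}$ of the cyclotomic character. If $\tau^i$ is a scalar, its multiplier is also $\lambda^{2i}$. Hence $p^b-1$ divides $i\sum_{j<b}(2e_j-1)p^j$. This sum is nonzero and has absolute value at most $(p^b-1)/(p-1)$. Thus $\tau^i$ is not a scalar for $0<i<p-1$.

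Over $\overline\ff_p$, every line is an intersection of Lagrangians, so a non-scalar map does not fix all Lagrangians. On the dense open cell of the Lagrangian Grassmannian given by symmetric matrices, its fixed points therefore satisfy a nonzero polynomial equation of degree at most $2$. This has at most $2p^{d-1}$ solutions over $\ff_p$. The cell has $p^d$ points, and its complement has $O(p^{d-1})$.
\end{proof}

\subsection{Coordinates on a cover}\label{sec:coord}
Let $\pi:Z\to\Ag$ be a cover of degree $e$. By the primitive element theorem and the ampleness of the Hodge bundle, we may choose modular forms $f\neq 0,f_1,\dots,f_r$ over $K$, of a common weight $k$, with the following properties. The locus $\UU=\{f\ne0\}$ of the Satake compactification is contained in $\Ag$. Its coordinate ring is generated by $t=(f_1/f,\dots,f_r/f)$. Finally,
$$\pi^{-1}(\UU)=\{(y,u): y\in\UU,\ P(t(y),u)=0\},$$
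where $P\in K[Y,U]$ is monic of degree $e$ in $U$, $Y=(Y_1,\dots,Y_r)$, and $Q\,\partial_UP=1$ on $\pi^{-1}(\UU)$ for some $Q\in K[Y,U]$. We write $t(z),u(z)$ for the coordinates of $z\in\pi^{-1}(\UU)$.

Fix $n_0$ such that all these forms and polynomials are defined over $\OO:=\OO_K[1/n_0]$. If $B/\Kb$ has good reduction at a finite place $w\nmid n_0$, and $f$ does not vanish at this reduction, then $B\in\UU$ and $t(B)$ is $w$-integral. The following is Hensel's lemma with a bound on degrees.

\begin{lemma}\label{lem:hensel}
For each $J\ge1$ there is $\Phi_J\in\OO[Y,U,Y']$, of degree $O(J)$, with the following property. Let $w\nmid n_0$ be a finite place of $\Kb$, and let $z,z'\in\pi^{-1}(\UU)(\Kb)$. Suppose that $t(z)$ is $w$-integral, that $|t(z')-t(z)|_w\le\rho<1$, and that $|u(z')-u(z)|_w<1$. Then
$$|u(z')-\Phi_J(t(z),u(z),t(z'))|_w\le\rho^J.$$
\end{lemma}
\begin{proof}
Put
$$R(\xi,\eta)=-Q(Y,U)\big(P(Y+\xi,U+\eta)-P(Y,U)-\eta\,\partial_UP(Y,U)\big).$$
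Each monomial $\xi^\beta\eta^b$ of $R$ has $|\beta|\ge1$ or $b\ge2$. Let $C$ bound the degrees of its coefficients in $(Y,U)$. Set $\eta_0=0$, and let $\eta_{j+1}$ be the part of $R(\xi,\eta_j)$ of degree at most $j+1$ in $\xi$. By induction, $\eta_j$ has no term of degree $0$ in $\xi$, and its terms of degree $i$ in $\xi$ have degree at most $C(2i-1)$ in $(Y,U)$. Indeed, a term arising from $\xi^\beta\eta^b$ has degree at most $C+C(2(i-|\beta|)-b)$, and $2|\beta|+b\ge2$.

Now specialize $(Y,U)=(t(z),u(z))$, $\xi=t(z')-t(z)$ and $\eta=u(z')-u(z)$. These values are $w$-integral, since $P$ is monic, and they satisfy $\eta=R(\xi,\eta)$. Thus $|\eta|_w\le\max(\rho,|\eta|_w^2)$, so $|\eta|_w\le\rho$. Also $|R(\xi,\eta)-R(\xi,\eta_j)|_w\le\rho|\eta-\eta_j|_w$, and induction gives $|\eta-\eta_j|_w\le\rho^{j+1}$. We may take $\Phi_J=U+\eta_J$ with $\xi=Y'-Y$.
\end{proof}

\section{Three estimates}\label{sec:est}

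\subsection{Statement of the estimates}
We keep the notation of Section \ref{sec:coord}. The first estimate bounds the number of Hecke points on a hypersurface, with explicit dependence on the hypersurface.

\begin{lemma}\label{lem:zero}
For each compact $\mathcal C\subset\hh$ there is a constant $C$ such that
$$T_a\one_{\{\Psi=0\}}(s)\le C\,\varkappa\,\|T_a\|_0^{2/(d+2)}$$
for all $a$ as in Section \ref{sec:hecke}, all $s\in\mathcal C$, and all nonzero modular forms $\Psi$ of weight $\varkappa\ge1$.
\end{lemma}

The second concerns only the fixed form $f$, but it is uniform in the base point and holds in positive characteristic. We write $M\,\|\,N$ if $M\mid N$ and $\gcd(M,N/M)=1$.

\begin{lemma}\label{lem:modp}
For each $\varepsilon>0$ there is a finite set $\mathcal M$ of positive integers such that:
\begin{itemize}
\item[i)] The integers $N$ for which there is no $M\in\mathcal M$ with $M\,\|\,N$ have density at most $\varepsilon$.
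\item[ii)] Let $p$ be sufficiently large, and let $B$ be a principally polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic $p$ which is an $\OO$-algebra. Then for each $M\in\mathcal M$, the proportion of $L\in\LL_M(B)$ with $f(B/L)=0$ is at most $\varepsilon$.
\end{itemize}
\end{lemma}

The third provides the auxiliary polynomial. It is the only place where we use that $\pi$ is not modular.

\begin{lemma}\label{lem:aux}
Suppose that $\pi$ is not modular. There are constants $C_1,C_2$ such that the following holds for all sufficiently large primes $p$, with $V=\lceil C_1\log p\rceil$.

Let $M_0,\dots,M_{V-1}$ be distinct Lagrangians of a symplectic $\ff_p$-space $E$ of dimension $2g$. Then there exist a polynomial $F(U_0,\dots,U_{V-1})$, of degree at most $1$ in each variable and with coefficients in $\{0,\pm1\}$, and a nonzero modular form $\Psi$ of weight at most $p^{C_2}$, with the following properties. Let $B/\Kb$ be principally polarized, let $\phi:E\to B[p]$ be a symplectic similitude, and let $z_i\in\pi^{-1}(\UU)(\Kb)$ lie above $B/\phi(M_i)$ for $0\le i<V$. Put $\alpha=F(u(z_0),\dots,u(z_{V-1}))$.
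\begin{itemize}
\item[i)] Suppose that $w\mid p$, that $t(z_0)$ is $w$-integral, and that for all $i$,
$$|t(z_i)-t(z_0)|_w\le p^{-1/p^{4g^2}},\qquad |u(z_i)-u(z_0)|_w<1.$$
Then $|\alpha|_w\le p^{-p^{4g^2+3}}$.
\item[ii)] If $\alpha=0$, then $\Psi$ vanishes at $B$.
\end{itemize}
\end{lemma}

\subsection{Proof of Lemma \ref{lem:zero}}
For a $\Gamma$-invariant Borel set $H\subset\hh$ and $0<\rho\le1$, let $H_\rho$ be its $\rho$-neighbourhood. Let $\beta(s,\rho)$ be the $\mu$-measure of the $\rho$-neighbourhood of $\Gamma s$. On that neighbourhood, $T_a\one_{H_\rho}$ is at least $T_a\one_H(s)$, because each $a\gamma$ is an isometry. Integrating over it and applying Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:smooth}
T_a\one_H(s)\le\mu(H_\rho)+\|T_a\|_0\,\beta(s,\rho)^{-1/2}.
\end{equation}
For $s\in\mathcal C$ one has $\beta(s,\rho)\gg\rho^{2d}$.

Now let $H=\{\Psi=0\}$. A ball of radius $2\rho$ centred in $H_\rho$ contains a ball of radius $\rho$ centred on $H$. By Lelong's inequality, it therefore meets $H$ in a set of $(2d-2)$-dimensional volume $\gg\rho^{2d-2}$. Integrating over the centre and unfolding gives
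$$\mu(H_\rho)\,\rho^{2d-2}\ll\rho^{2d}\,\nu_{d-1}(H).$$
By Proposition \ref{prop:vol}ii), $\mu(H_\rho)\ll\varkappa\rho^2$. Thus $T_a\one_H(s)\ll\varkappa\rho^2+\|T_a\|_0\,\rho^{-d}$, and it remains to let $\rho$ tend to $\|T_a\|_0^{1/(d+2)}$. \qed

\subsection{Proof of Lemma \ref{lem:modp}}
Put $\varepsilon'=\varepsilon/d$. For a proper Zariski-closed subset $W\subset\Ag(\cc)$ and a prime $\ell$, let
$$W(\ell)=\{s: T_\ell\one_W(s)\ge\varepsilon'\}.$$
On the moduli space with level $3\ell$ structure, the maps $B\mapsto B/L$ are finitely many finite morphisms to $\Ag$. Hence $W(\ell)$ is Zariski-closed and $\dim W(\ell)\le\dim W$.

We claim that, if $W\ne\emptyset$, the inequality is strict for all large $\ell$; here $\dim\emptyset=-1$. Let $j=\dim W$ and $\eta>0$. Choose $H\subset\Ag(\cc)$ with compact complement whose $1$-neighbourhood has $\mu$-measure less than $\eta$. Since $W$ lies in the zero set of a nonzero modular form, Lemma \ref{lem:zero} and Proposition \ref{prop:cou} show that $W(\ell)\subset H$ for large $\ell$. If such an $\ell$ has $\dim W(\ell)=j$, then Proposition \ref{prop:vol}i) and \eqref{eq:adj} give
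$$\varepsilon'c\le\int_{W(\ell)}T_\ell\one_W\,d\nu_j=\int_WT_\ell\one_{W(\ell)}\,d\nu_j\le\int_WT_\ell\one_H\,d\nu_j .$$
By \eqref{eq:smooth}, $\limsup_\ell T_\ell\one_H(s)\le\eta$ for each $s$. As $\nu_j(W)$ is finite, the upper limit of the last integral is at most $\eta\,\nu_j(W)$. Choosing $\eta<\varepsilon'c/\nu_j(W)$ proves the claim.

Let $W_0=\{f=0\}$. By the claim and the divergence of $\sum1/\ell$, we may successively choose disjoint finite sets of primes $\mathcal P_1,\dots,\mathcal P_d$ with two properties. First,
$$\prod_{\ell\in\mathcal P_i}\Big(1-\frac{\ell-1}{\ell^2}\Big)\le\varepsilon'\qquad(1\le i\le d).$$
Second, for all choices of $\ell_i\in\mathcal P_i$, the sets $W_i=W_{i-1}(\ell_i)$ satisfy $\dim W_i\le d-1-i$. Let $\mathcal M$ be the set of products $\ell_1\cdots\ell_d$. The first property gives i).

Since $T_{\ell_i}\one_{W_{i-1}}\le\varepsilon'+\one_{W_i}$ and $W_d=\emptyset$, we have $T_M\one_{W_0}\le\varepsilon$ on all of $\Ag(\cc)$ for $M\in\mathcal M$. Consider the moduli stack of principally polarized abelian varieties over $\OO[1/M]$, which is of finite type. The locus on which the inequality in ii) fails is constructible, and we have shown that it has no point of characteristic $0$. By Chevalley's theorem it lies above finitely many primes. This proves ii). \qed

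\subsection{Proof of Lemma \ref{lem:aux}. Part 1: Construction of $F$}
The constant $C_1$ will be chosen below. Whatever its value, $V\le p$ for large $p$, and this is all we use until then.

Identify $p$-th roots of unity with $\ff_p$ by means of $e^{2\pi\sqrt{-1}/p}$, and fix $c\in\ff_p^\times$. Since $\Gamma\to\Sp_{2g}(\ff_p)$ is surjective, Section \ref{sec:hecke} provides integral similitudes $\gamma_0,\dots,\gamma_{V-1}$ of multiplier $p$, depending on $c$ and lying in distinct cosets $\Gamma\gamma_i$, with the following property. For each pair $(B,\phi)$ with $\phi$ of multiplier $c$, there is $s\in\hh$ such that
\begin{equation}\label{eq:unif}
B\cong B_s,\qquad B/\phi(M_i)\cong B_{\gamma_is}\quad(0\le i<V).
\end{equation}
As $p\gamma_i^{-1}$ is integral, $\gamma_i\Gamma(p)\gamma_i^{-1}\subset\Gamma$. Hence $f|\gamma_i$ and $f_j|\gamma_i$ are modular forms on $\Gamma(p)$, and their quotients are the coordinates of $t(\gamma_is)$.

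Let $\mathcal X$ be the set of all points $(t(z_0),\dots,t(z_{V-1}),u(z_0))$ arising from data $B,\phi,z_i$ as in the lemma. It is stable under $\Gal(\Kb/K)$, since $\phi$ may have any multiplier. Put
$$J_0=p^{4g^2+3},\qquad J=p^{4g^2}J_0,\qquad m=p^2J.$$
Let $\Lambda$ be the module of functions on $\mathcal X$ given by polynomials in $\OO[Y^{(0)},\dots,Y^{(V-1)},U]$ of degree at most $m$. It is finitely generated and torsion-free. By Galois stability, its rank equals the dimension of its complex span.

To bound this dimension, we treat each of the $p-1$ values of $c$ separately. Division by $P(Y^{(0)},U)$ makes the degree in $U$ less than $e$, while the degree in the other variables remains at most $Cm$ for some fixed integer $C$. Substitute $Y^{(i)}=t(\gamma_is)$ and multiply by $\prod_i(f|\gamma_i)^{Cm}$. The $e$ coefficients then become modular forms of weight $CmkV$ on $\Gamma(p)$. By Lemma \ref{lem:dim}, the rank of $\Lambda$ is therefore at most a power of $p$ with exponent depending only on $g$, once $p$ is large. Consequently
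$$|\Lambda/p^{J_0}\Lambda|<2^{p^{C_0}}$$
for large $p$, with $C_0$ depending only on $g$. We take $C_1=C_0/\log2$, so that $2^V\ge p^{C_0}$.

For $S\subset\{0,\dots,V-1\}$, put $G_S=\prod_{i\in S}\Phi_J(Y^{(0)},U,Y^{(i)})$. Its degree is $O(JV)$, hence at most $m$ for large $p$. There are $2^{2^V}$ sums of the $G_S$ with coefficients in $\{0,1\}$, so two of them agree in $\Lambda/p^{J_0}\Lambda$. Subtracting, we find $c_S\in\{0,\pm1\}$, not all zero, such that $\sum_Sc_SG_S$ agrees on $\mathcal X$ with $p^{J_0}$ times a polynomial over $\OO$. Define
$$F=\sum_Sc_S\prod_{i\in S}U_i\ne0 .$$

In the situation of i), all coordinates of the $z_i$ are $w$-integral. The value of $\sum_Sc_SG_S$ at the corresponding point of $\mathcal X$ thus has absolute value at most $p^{-J_0}$. By Lemma \ref{lem:hensel}, it differs from $\alpha$ by at most $p^{-J/p^{4g^2}}=p^{-J_0}$. This proves i).

\subsection{Proof of Lemma \ref{lem:aux}. Part 2: Construction of $\Psi$}
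Let $D=\{f=0\}\subset\hh$. The equation $P(t(s),u)=0$ defines an unramified covering of $\hh\setminus D$ of degree $e$. Its quotient by $\Gamma$ is the connected space $\pi^{-1}(\UU)(\cc)$, so $\Gamma$ permutes its connected components transitively. If these had degree $1$, then $Z$ would be birational over $\Ag$ to $\Gamma'\backslash\hh$, with $\Gamma'$ the stabilizer of a component. By normality, $\pi$ would be modular. So every component $\Sigma$ has degree $>1$.

Since $\hh$ is simply connected, $\pi_1(\hh\setminus D)$ is generated by meridians around smooth points of $D$. For each $\Sigma$ we may therefore fix a smooth point $s_\Sigma\in D$ whose meridian moves some sheet of $\Sigma$. The same then holds at $\gamma s_\Sigma$ for all $\gamma$ in the stabilizer $\Gamma_\Sigma$, which has index at most $e$ in $\Gamma$. The finitely many points $s_\Sigma$ do not depend on $p$.

Fix $c$ and the corresponding $\gamma_i$. We first claim:

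\smallskip
$(*)$ For large $p$, and for each $\Sigma$ and $j$, there is $\gamma\in\Gamma_\Sigma$ such that $\gamma_i\gamma_j^{-1}\gamma s_\Sigma\notin D$ for all $i\ne j$.
\smallskip

Indeed, $a=\gamma_i\gamma_j^{-1}$ lies in $\Sp_{2g}(\zz[1/p])\setminus\Gamma$. The proportion of $\gamma\in\Gamma$ with $a\gamma s_\Sigma\in D$ is $T_a\one_D(s_\Sigma)$. By Lemma \ref{lem:zero} and Proposition \ref{prop:cou}, this is $O(p^{-2\theta/(d+2)})$. As $V=O(\log p)$, the sum of these proportions over $i\neq j$ is less than $1/e$ for large $p$. This proves $(*)$.

Let $\hh^\circ=\hh\setminus\bigcup_i\gamma_i^{-1}D$. On a small ball in $\hh^\circ$, let $u_i(s)$ be any holomorphic root of $P(t(\gamma_is),U)$, for $0\le i<V$. We next claim:

\smallskip
$(**)$ The functions $\prod_{i\in S}u_i$, with $S\subset\{0,\dots,V-1\}$, are linearly independent over $\cc$.
\smallskip

Otherwise choose a nontrivial relation in $u_0,\dots,u_j$ with $j$ minimal. It has the form $F_1u_j+F_0=0$, where $F_0,F_1$ are polynomials in $u_0,\dots,u_{j-1}$. By minimality, the function $F_1$ is not zero. Let $\Sigma$ be the component containing the points $(\gamma_js,u_j(s))$, and let $\gamma$ be as in $(*)$. A small ball $\mathcal B$ around $\gamma_j^{-1}\gamma s_\Sigma$ misses $\gamma_i^{-1}D$ for all $i\ne j$. The complement of a proper analytic subset in $\Sigma$ is connected. We may therefore continue all the $u_i$ along a path in $\hh^\circ$ ending in $\mathcal B$, in such a way that $u_j$ arrives on a sheet which is moved by a meridian of $\gamma_j^{-1}D$ in $\mathcal B$. This meridian fixes $u_0,\dots,u_{j-1}$, and so it fixes $u_j=-F_0/F_1$. This contradiction proves $(**)$.

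Now form the product
$$\Psi_c(s)=\prod_{(u_0,\dots,u_{V-1})}F(u_0,\dots,u_{V-1}),$$
where each $u_i$ runs over the $e$ roots of $P(t(\gamma_is),U)$. By $(**)$, it is not identically zero. By the theorem on symmetric functions, it is a polynomial in the $t(\gamma_is)$, of degree at most $Ce^V$ in each, for some fixed integer $C$. Hence $\Psi_c\prod_i(f|\gamma_i)^{Ce^V}$ is a nonzero modular form on $\Gamma(p)$ of weight $CkVe^V$. Let $\Psi$ be the product, over $c\in\ff_p^\times$, of the norms of these forms. Since $V=O(\log p)$, its weight is at most $p^{C_2}$ for a suitable $C_2$.

Finally, if $\alpha=0$, then $\Psi_c(s)=0$ for the $c$ and $s$ of \eqref{eq:unif}, so $\Psi$ vanishes at $B$. This proves ii). \qed

\section{Proof of the main results}\label{sec:proof}

We begin with the choice of primes. All but $o(X)$ integers $N\le X$ have prime factors $p\,\|\,N$ and $q\,\|\,N$ with
\begin{equation}\label{eq:primes}
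\log X\le p\le\exp\big((\log X)^{1/3}\big),\qquad \exp\big((\log X)^{1/2}\big)\le q\le X^{1/2}.
\end{equation}
This follows from the Tur\'an--Kubilius inequality, since in each of these ranges the sum of $1/\ell$ over primes $\ell$ tends to infinity, while the sum of $1/\ell^2$ tends to $0$. For such $N$, one has $\|T_N\|_0\le\|T_q\|_0=o(1)$. By Lemma \ref{lem:zero}, almost all members of the isogeny class therefore avoid any given proper closed subset of $\Ag$.

\begin{proof}[Proof of Theorem \ref{thm:points}]
Call $L$ \emph{exceptional} if $y_L\in\pi(Z(\Omega))$, and let $\delta(N)$ be the proportion of exceptional $L$ in $\LL_N(A)$. Fix $\varepsilon>0$, and take $\mathcal M$ from Lemma \ref{lem:modp}. Let $N\le X$ have factors $p,q$ as in \eqref{eq:primes}, and a factor $M\,\|\,N$ with $M\in\mathcal M$. This excludes at most $(\varepsilon+o(1))X$ integers. It suffices to prove that
\begin{equation}\label{eq:goal}
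\delta(N)\le2\varepsilon+o(1)\qquad(X\to\infty),
\end{equation}
uniformly in such $N$.

For large $X$, the prime $p$ exceeds $e$, does not divide $n_0M$, and is large enough for Lemmas \ref{lem:inertia}, \ref{lem:modp} and \ref{lem:aux}. Fix a place $w\mid p$ of $\Kb$. Take $\tau$ from Lemma \ref{lem:inertia} and $V$ from Lemma \ref{lem:aux}. Write $N=pN'$, and accordingly $L=L_p\oplus L'$ for $L\in\LL_N(A)$. Put $G_1=\Gal(\Kb/K(A[p]))$. By the criterion of N\'eron--Ogg--Shafarevich, $\tau$ acts trivially on the torsion of order prime to $p$.

\smallskip
\emph{Step 1: Discarding two small sets of Lagrangians.}
First discard those $L$ for which the Lagrangians $\tau^iL_p$, $0\le i<V$, are not distinct. By Lemma \ref{lem:inertia}, their proportion is $O(V/p)=o(1)$.

Call $L$ \emph{bad} if $f$ vanishes at the reduction of $A/L$ at $w$. For fixed $L_1\in\LL_{N/M}(A)$, the Lagrangians of $A[M]$ correspond bijectively to those of the $M$-torsion of the reduction of $A/L_1$. By Lemma \ref{lem:modp}, the proportion of bad $L$ is thus at most $\varepsilon$. We discard all $G_1$-orbits of which more than half is bad. Together they form a proportion at most $2\varepsilon$ of $\LL_N(A)$.

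For each remaining $L_p$, apply Lemma \ref{lem:aux} with $E=A[p]$ and $M_i=\tau^iL_p$. We obtain a polynomial $F_{L_p}$ and a modular form $\Psi_{L_p}$. We will show that every remaining exceptional $L$ satisfies
\begin{equation}\label{eq:van}
\Psi_{L_p}(A/L')=0 .
\end{equation}
Fix such an $L$ and a point $z\in Z(\Omega)$ above $y_L$. Some conjugate of $L$ is not bad, so $y_L\in\UU$. Put
$$\alpha=F_{L_p}\big(u(z),u(\tau z),\dots,u(\tau^{V-1}z)\big).$$

\smallskip
\emph{Step 2: One has $\sigma\tau^iz=\tau^i\sigma z$ for all $\sigma\in G_1$ and all $i$.}
Let $\Omega_0\subset\Omega$ be generated over $K^{\mathrm{ab}}$ by $A[p]$ and by the torsion of order prime to $p$. The commutator $\sigma^{-1}\tau^{-i}\sigma\tau^i$ is trivial on $\Omega_0$. The group $\Gal(\Omega/\Omega_0)$ embeds into the kernel of $\GL_{2g}(\zz_p)\to\GL_{2g}(\ff_p)$, so it is a pro-$p$ group. Since $p\,\|\,N$, it fixes $y_L$. It therefore permutes the $\Omega$-points above $y_L$. There are at most $e<p$ of these, so it fixes $z$.

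\smallskip
\emph{Step 3: Many conjugates of $\alpha$ are small.}
Let $\sigma\in G_1$ be such that $\sigma L$ is not bad, and put $z_i=\tau^i\sigma z$. By Step 2,
$$\sigma\alpha=F_{L_p}(u(z_0),\dots,u(z_{V-1})).$$
The point $z_i$ lies above $A/(M_i\oplus\sigma L')=B/\phi(M_i)$. Here $B=A/\sigma L'$, and $\phi:A[p]\to B[p]$ is the similitude induced by the quotient map.

The coordinates of $z_0$ are $w$-integral. Since $\tau$ lies in the inertia group, those of $z_i=\tau^iz_0$ are congruent to them modulo the maximal ideal of $w$. Moreover, $t(z_i)$ has coordinates in $K(A[N])$, whose ramification index over $\qq$ at $w$ is at most $|\GL_{2g}(\ff_p)|\le p^{4g^2}$. Hence the hypotheses of Lemma \ref{lem:aux}i) hold, and
$$|\sigma\alpha|_w\le p^{-p^{4g^2+3}}.$$

\smallskip
\emph{Step 4: One has $\alpha=0$.}
The elements $\sigma$ of Step 3 form at least half of $G_1$, and $G_1$ has index at most $[K:\qq]p^{4g^2}$ in $\Gal(\Kb/\qq)$. If $\alpha\ne0$, then \eqref{eq:liou} gives
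$$h(\alpha)\ge\frac{p^3\log p}{2[K:\qq]}.$$
On the other hand, $u(z)$ is a root of the monic polynomial $P(t(y_L),U)$, so $h(u(z))=O(\log N)$ by Proposition \ref{prop:height}. Its conjugates have the same height. The polynomial $F_{L_p}$ has at most $2^V$ terms, with coefficients $\pm1$, and has degree at most $1$ in each variable. Therefore
$$h(\alpha)\le V\big(h(u(z))+\log2\big)=O(V\log N)=O(p\log p),$$
since $\log N\le p$. For large $X$ these bounds are incompatible, so $\alpha=0$. Now \eqref{eq:van} follows from Lemma \ref{lem:aux}ii), applied to $B=A/L'$ and the points $\tau^iz$.

\smallskip
\emph{Step 5: Counting.}
For fixed $L_p$, the proportion of $L'\in\LL_{N'}(A)$ satisfying \eqref{eq:van} is $T_{N'}\one_{\{\Psi_{L_p}=0\}}(A)$. Since $q\,\|\,N'$, we have $\|T_{N'}\|_0\le\|T_q\|_0$. By Lemma \ref{lem:zero} and Proposition \ref{prop:cou}, this proportion is
$$O\big(p^{C_2}q^{-2\theta/(d+2)}\big),$$
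which is $o(1)$ by \eqref{eq:primes}, uniformly in $L_p$. Together with Step 1, this proves \eqref{eq:goal}.
\end{proof}

We obtain Theorem \ref{thm:main} from a more precise statement on Galois groups. Modular covers are preserved under taking subcovers, conjugates and composita. Hence a Galois cover $\widetilde Z\to\Ag$ with group $G$ has a largest modular subcover $\widetilde Z/I$, and $I$ is normal in $G$.

\begin{theorem}\label{thm:galois}
Let $\widetilde Z\to\Ag$ be a Galois cover over $K$ with group $G$, and let $I$ be as above. Then, for almost all members $y_L$ of the isogeny class of $A$, the Galois group over $\Omega$ of the specialization at $y_L$ contains $I$.
\end{theorem}
\begin{proof}
The cover is \'etale above almost all $y_L$. For such a point, let $H\le G$ be the Galois group of the specialization over $\Omega$. Then $\widetilde Z/H$ has an $\Omega$-point above $y_L$. If $H$ does not contain $I$, then $\widetilde Z/H$ is not modular. Now apply Theorem \ref{thm:points} to the finitely many covers of this form.
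\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enlarging $K$ only enlarges $\Omega$, so we may assume that the Galois closure $\widetilde Z$ of $\pi$ is geometrically irreducible. Write $Z=\widetilde Z/H$. The subcover $\widetilde Z/IH$ of $Z$ is modular, whence $IH=G$. Thus $I$ is transitive on $G/H$, and the assertion follows from Theorem \ref{thm:galois}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kor:open}]
Since $\Omega/K$ is Galois, the set of $L$ violating either conclusion is stable under $\Gal(\Kb/K)$. The group $\GSp_{2g}(\widehat\zz)$ is transitive on $\LL_N(A)$. If the Galois image has index $i$, then each Galois orbit has at least $|\LL_N(A)|/i$ elements. So $\delta(N)$ is either $0$ or at least $1/i$, and the latter happens only for a set of $N$ of density $0$.
\end{proof}

\appendix
\section{An application: Serre's obstruction in an isogeny class}

Let $B$ be a principally polarized abelian threefold over a field of characteristic $0$, and suppose that $B$ is geometrically the Jacobian of a smooth plane quartic. Serre \cite{La} showed that there is a character of order at most $2$ whose twist of $B$ is a Jacobian over the given field. This character is trivial if and only if $B$ itself is a Jacobian. In an isogeny class, it is almost never accounted for by torsion points or by abelian extensions of $K$:

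\begin{theorem}
Let $A$ be a principally polarized abelian threefold over a number field $K$. Then almost all members $A/L$ of its isogeny class are Jacobians of smooth plane quartics over $\Kb$, but are not isomorphic over $K^{\mathrm{ab}}(A_{\mathrm{tors}})$, as polarized varieties, to the Jacobian of any curve.
\end{theorem}
\begin{proof}
Jacobians of smooth plane quartics fill a dense open subset of $\mathcal A_3$. So the first assertion follows from the opening paragraph of Section \ref{sec:proof}.

For the second, we may assume $\mu_3\subset K$. Let $\mathcal M_{3,3}$ and $\mathcal A_{3,3}$ be the fine moduli spaces of curves of genus $3$ and of principally polarized abelian threefolds, both with symplectic level $3$ structure. They are smooth and geometrically irreducible of dimension $6$. Let $Z$ be the normalization of $\mathcal A_3$ in the function field of $\mathcal M_{3,3}$. The Torelli map is quasi-finite, so $\mathcal M_{3,3}$ is open in $Z$ by Zariski's main theorem. If $Z$ were modular, then $Z\to\mathcal A_{3,3}$ would be \'etale. However, the Torelli map is ramified along the hyperelliptic locus \cite{OS}. Thus $Z$ is not modular.

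If $A/L$ is the Jacobian of a curve over $\Omega$, then this curve defines an $\Omega$-point of $\mathcal M_{3,3}$ above $y_L$, because the $3$-torsion of $A/L$ is rational over $\Omega$. By Theorem \ref{thm:points}, this fails for almost all $L$.
\end{proof}

\end{document}
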